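# Perfect Morse functions on symplectic 4-manifolds up to a bounded distance from the Bogomolov–Miyaoka–Yau line

Claude

*Autonomous unpublished manuscript*

**Abstract.** There is a constant $C_0$ such that every pair of integers $(\chi,c)$ with $0\le c\le 9\chi-C_0$ is realized as $(\chi_h,c_1^2)$ by infinitely many homeomorphic, pairwise nondiffeomorphic, irreducible symplectic 4-manifolds without 1- and 3-handles. They can be chosen non-spin, and they can be chosen spin whenever Rokhlin's theorem allows it. We also construct examples on the line $c_1^2=9\chi_h-99$ for every $\chi_h\ge35$.

## 1. Introduction

Manifolds are smooth and oriented. For a closed 4-manifold put
$$\chi_h=\tfrac14(e+\sigma),\qquad c_1^2=2e+3\sigma,\qquad \delta=9\chi_h-c_1^2=\chi_h-\sigma .$$
The *defect* $\delta$ vanishes on the Bogomolov–Miyaoka–Yau (BMY) line. Call a closed connected 4-manifold *perfect* if it has a handle decomposition without 1- and 3-handles. Equivalently, it is simply connected and has a perfect Morse function.

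### Previous results

Using [BH], Baykur [B1] constructed irreducible perfect 4-manifolds with any prescribed signature and allowed spin type, and with arbitrarily large Euler characteristic. His explicit examples of signature zero have $b^+=271$. Infinite families of perfect manifolds in one homeomorphism type are known for homotopy elliptic surfaces, where $c_1^2=0$, by work of Akbulut [Ak], Monden–Yabuguchi [MY] and Lee–Yun [LY].

With no condition on handles, much more is known about simply connected symplectic 4-manifolds of non-positive signature; see [B2] for the smallest examples of signature zero. In positive signature the following is known.

- Stipsicz [S1] gave a sequence with $c_1^2/\chi_h\to9$.
- J. Park [P] and Braungardt–Kotschick [BK] filled wedges of slope less than 9.
- For even $s\ge0$, let $\Lambda_s$ be the least odd number such that, for every odd $q\ge\Lambda_s$, the form $sE_8\oplus qH$ is realized by infinitely many irreducible symplectic and infinitely many irreducible non-symplectic manifolds. Akhmedov–Park–Urzúa [APU] proved $\Lambda_s\le 8s+O(s^{6/7})$. Fushida-Hardy–Harris–Park [FHP] improved the error to $O(s^{4/5}\log^2s)$, assuming Cramér's conjecture. They also noted that the conjectural symplectic BMY inequality gives $\Lambda_s\ge 8s-1$.
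- Rito–Roulleau [RR] derived from the Cartwright–Steger surface a tower of complex surfaces with $\delta=18$, which are conjecturally all simply connected.

### New results

**Theorem A.** *There is a constant $C_0$ such that the following holds for all integers $\chi,c$ with*
$$0\le c\le 9\chi-C_0 .$$

1. *There is a simply connected non-spin homeomorphism type with $(\chi_h,c_1^2)=(\chi,c)$ that contains infinitely many pairwise nondiffeomorphic perfect irreducible symplectic 4-manifolds. It also contains infinitely many perfect irreducible 4-manifolds with no symplectic structure.*
2. *If $c\equiv8\chi\pmod{16}$, there is also a spin homeomorphism type with these properties.*

*In (1) one can take $C_0=946$.*

Thus for every signature $\sigma$ and every allowed spin type, *every* odd $b^+\ge\max(2\sigma+2C_0,\,-\sigma/4)-1$ occurs, each with infinitely many perfect smooth structures. This contains the main theorem of [B1].

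To my knowledge Theorem A is new even with the word "perfect" deleted. For example, it gives the unconditional bound
$$\Lambda_s\le 8s+O(1).$$
The condition $c\ge0$ is necessary for minimal symplectic manifolds with $b^+>1$ [T], and the congruence in (2) is Rokhlin's. If the symplectic BMY inequality holds, the region is therefore optimal up to the value of $C_0$. We do not compute $C_0$ in the spin case.

**Theorem B.** *For every integer $\chi\ge35$ there is a perfect, irreducible, non-spin symplectic 4-manifold with $\chi_h=\chi$ and $c_1^2=9\chi-99$. It is a genus-19 Lefschetz fibration over $S^2$. In particular, $\chi=99$ gives a perfect exotic $\#_{197}(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$.*

The proof has two main steps. First, suitable torus sums and knot surgeries preserve perfectness. Second, a cyclic cover of a Lefschetz fibration over the torus can be cut open and capped off at a cost independent of the degree. Applied to a ball quotient, this gives fibrations over $S^2$ of bounded defect.

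Cancelling 1-handles against vanishing cycles in both halves of a fiber sum is the idea of [B1]. Filling regions by torus sums goes back to Gompf [G]. The preprint [BSS] is used only in Section 7, for Theorem B and the number 946.

## 2. Two operations on splittings

Corners are smoothed without comment. A compact 4-manifold is *simple* if it is obtained from $B^4$ by attaching 2-handles.

A knot in $\partial A$ is a *belt circle of $A$* if it is the belt circle of $h$ for some decomposition $A=A_0\cup h$, with $A_0$ simple and $h$ a 2-handle. By isotopy extension, this depends only on the isotopy class of the knot, and $h\cap\partial A$ can be taken to be any given tubular neighborhood of it.

A *splitting* of a closed manifold is a decomposition $X=A\cup_YB$ with $A$ and $B$ simple. Turning $B$ upside down shows that $X$ is then perfect.

Let $T\subset Y$ be an oriented torus. Choose oriented coordinates $\nu T=T\times D^2$ in which $A$ and $B$ correspond to the lower and upper half discs. Given another such torus $T'\subset Y'\subset X'$ and an orientation-preserving diffeomorphism $\varphi:T\to T'$, form the torus sum $X\#_TX'$ with the gluing map $(x,z)\mapsto(\varphi(x),-\bar z)$. All our torus sums are of this form.

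**Lemma 2.1.** *Let $X=A\cup_YB$ and $X'=A'\cup_{Y'}B'$ be splittings, with tori $T\subset Y$ and $T'\subset Y'$. Suppose that each of $A'$ and $B'$ has a belt circle meeting $T'$ transversely in one point. Then $X\#_TX'$ has a splitting whose hypersurface contains $Y\setminus\nu T$.*

*Proof.* The gluing preserves the lower and upper semicircles. So the sum is $A''\cup B''$, where $A''$ is obtained by gluing $A\setminus\nu T\cong A$ to $A'\setminus\nu T'\cong A'$ along a thickened torus $T\times I$. Equivalently,
$$A''\cong A\cup (T\times I\times[0,1])\cup A'.$$

Write $A'=A_0'\cup h$, where the belt circle $\gamma$ of $h$ meets the thickened torus in $\{p\}\times I$. Give $T$ a handle decomposition with one 0-handle, two 1-handles, and one 2-handle containing $p$ in its interior. Each $k$-handle of $T$ gives a $(k+1)$-handle attached to $A\sqcup A'$. Hence $A''$ is $A\natural A'$ with two 2-handles and one 3-handle attached.

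The boundary sum and the two 2-handles miss $\gamma$. The attaching sphere of the 3-handle meets $\gamma$ transversely in one point, so the 3-handle cancels $h$. Thus $A''$ is $A\natural A_0'$ with two 2-handles attached, and it is simple. The same argument applies to $B''$. ∎

Now let $T=S^1\times m$, with $m$ a circle, and let $K\subset S^3$ be a knot with exterior $E_K$. Knot surgery [FS] replaces $S^1\times(m\times D^2)$ by $S^1\times E_K$. The curve $m$ becomes a meridian of $K$, and $\partial D^2$ becomes a longitude. The result is denoted $X_K$.

**Lemma 2.2.** *Let $X=A\cup_YB$ be a splitting and let $T=S^1\times m\subset Y$. Suppose that $\{pt\}\times m$ is a belt circle of both $A$ and $B$. If $K$ is a two-bridge knot, then $X_K$ has a splitting whose hypersurface contains $Y\setminus\nu T$.*

*Proof.* We first describe $E_K$. A bridge sphere cuts it into two exteriors of trivial two-string tangles. Let $R_-,R_+\subset\partial E_K$ be the meridional annuli around the two strings of the first tangle. In each tangle, a disc separating the strings cuts the exterior into collars of the two annuli. The first disc is the cocore of a 1-handle and the second is the core of a 2-handle. Therefore:

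$(*)$ $E_K$ is obtained from collars of $R_-$ and $R_+$ by attaching a 1-handle joining them, and then a 2-handle.

Write $X=A\cup (Y\times[-1,1])\cup B$. Let $S^1\times R$ be a neighborhood of $T$ in $Y$, where $R$ is an annulus with core $m$. Let $Y_0$ be the closure of its complement. The surgery replaces the solid torus $R\times[-1,1]$ by $E_K$, and we may assume that $R\times\{\pm1\}$ becomes $R_\pm$.

Divide $S^1$ into two arcs $I$ and $J$. By hypothesis we can write $A=A_0\cup h_A$ and $B=B_0\cup h_B$, with $A_0,B_0$ simple and
$$h_A\cap\partial A=J\times R_-,\qquad h_B\cap\partial B=I\times R_+ .$$
Now let the two handles change sides. We have $X_K=A_K\cup B_K$, where
$$A_K=A_0\cup(I\times E_K)\cup h_B\cup (Y_0\times[-1,0]),$$
$$B_K=B_0\cup(J\times E_K)\cup h_A\cup (Y_0\times[0,1]).$$
In each line the last piece is a collar on part of the boundary, so it does not affect the diffeomorphism type.

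The piece $I\times E_K$ is glued to $A_0$ along $I\times R_-$, and to the 4-ball $h_B$ along $I\times R_+$. By $(*)$, $A_K$ is obtained from $A_0\sqcup B^4$ by attaching a 1-handle joining the two components, and then a 2-handle. So $A_K$ is $A_0$ with one 2-handle attached, and it is simple. By symmetry, so is $B_K$. ∎

## 3. Blocks

We use standard facts on Lefschetz fibrations from [GS, Chapters 8 and 10]. Let $F$ be a closed surface of genus $g\ge1$. A *word* $W$ is a sequence of $|W|$ positive Dehn twists along essential curves. It defines a Lefschetz fibration $L(W)\to D^2$, obtained from $F\times D^2$ by attaching one 2-handle for each letter.

A word is a *relator* if its product in $\mathrm{Mod}(F)$ is 1. Then $\partial L(W)=F\times S^1$, and $X_W=L(W)\cup (F\times D^2)$ has $e(X_W)=4-4g+|W|$. Put $\sigma(W)=\sigma(X_W)$. This is additive under concatenation of relators. In genus one we use the boundary identification coming from an elliptic surface with a section.

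Let $F^\circ$ be $F$ minus an open disc. Curves $v_1,\dots,v_{2g}\subset F^\circ$ form a *cancelling system* if there are disjoint arcs $\alpha_1,\dots,\alpha_{2g}$, cutting $F^\circ$ into a disc, such that $v_i$ crosses $\alpha_i$ once and misses $\alpha_j$ for $j>i$. A geometric symplectic basis is a cancelling system. So is a chain of $2g$ curves: its neighborhood is $F^\circ$, and we take for $\alpha_i$ an arc across the annulus around $v_i$.

**Lemma 3.1.** *Attaching 2-handles to $F^\circ\times D^2$ along a cancelling system, placed in distinct fibers over $\partial D^2$, gives $B^4$. Hence $L(W)$ is simple if the curves of $W$ include a cancelling system.*

*Proof.* The 1-handles of $F^\circ\times D^2$ have cocores $\alpha_i\times D^2$. Cancel them against $v_1,v_2,\dots$ in this order. At step $i$ the curve $v_i$ misses all later 1-handles, so sliding over it creates no new intersections with their belt spheres. The remaining handles of $L(W)$ have index 2. ∎

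Call a relator *good* if it has the form $W't_\gamma$, where $\gamma$ is nonseparating and the curves of $W'$ include a cancelling system. A *block* is a fiber sum
$$Z=Z(W_-,W_+)=L(W_-)\cup_{F\times S^1}L(W_+)$$
of two good relators with the same last curve $\gamma$. It comes with a torus $T_Z=\beta\times S^1$, where $\beta\subset F$ is a curve crossing $\gamma$ once.

**Lemma 3.2.** *Let $Z$ be a block.*

1. *The displayed decomposition is a splitting, and $\gamma\times\{pt\}$ is a belt circle of both halves.*
2. *$Z\setminus T_Z$ is simply connected, and it is non-spin if $Z$ is non-spin.*
3. *$Z$ is minimal and has a symplectic form for which $T_Z$ is symplectic.*

*Proof.* (1) By Lemma 3.1, $L(W')$ is simple. The last handle is attached along $\gamma$ with framing $-1$ relative to the fiber. A push-off of $\gamma$ into the adjacent reference fiber therefore meets the meridian of the surgery solid torus once. So it is isotopic to the core of that solid torus, which is the belt circle.

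(2) Any curve $v$ occurring in both words bounds a thimble on each side. The two thimbles form a sphere $S_v$ of square $-2$ that meets $F\times S^1$ in $v\times\{pt\}$. The sphere $S_\gamma$ meets $T_Z$ transversely once, so $\pi_1(Z\setminus T_Z)=\pi_1(Z)=1$. If $Z\setminus T_Z$ is spin, then $w_2(Z)$ is zero or dual to $T_Z$. Evaluating on $S_\gamma$ excludes the second case.

(3) $Z$ is the symplectic sum of $X_{W_-}$ and $X_{W_+}$ along fibers. A fiber sum of nontrivial relatively minimal Lefschetz fibrations is minimal [U]. The symplectic form is a product on the neck, so $T_Z$ is Lagrangian. Since $T_Z\cdot S_\gamma=\pm1$, a small perturbation of the form makes $T_Z$ symplectic [G, Lemma 1.6]. ∎

### Spin blocks

Spin structures on $F$ correspond to quadratic forms $q:H_1(F;\mathbb Z/2)\to\mathbb Z/2$. Here $q(v)=1$ means that the simple closed curve $v$ inherits the non-bounding spin structure [J]. Call such a curve *admissible*, and call a word admissible if all its curves are. The spin structure $q$ on $F\times D^2$ extends over $L(W)$ exactly when $W$ is admissible [S2].

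If $W$ is an admissible relator, the induced spin structure on $F\times S^1$ is the product of $q$ with a spin structure on $S^1$. Say that $W$ has *type* 0 or 1 according as the latter is bounding or non-bounding. We use two facts.

- If $X_W$ is not spin, then $W$ has type 1. Otherwise the spin structure would extend over the last $F\times D^2$.
- Type is additive mod 2 under concatenation. Indeed, a spin pair of pants has an even number of non-bounding boundary circles.

A *spin block* is a block in which $W_-$, $W_+$ and $\beta$ are admissible for the same $q$, and both relators have type 1. A spin block is a spin manifold. Its torus inherits the product of two non-bounding structures. This is the unique spin structure of Arf invariant 1 on the torus, so every diffeomorphism preserves it. Consequently, torus sums of spin manifolds along tori with this induced structure are spin.

### Four small blocks

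Let $a,b$ be the standard curves on the torus. In genus $g$, let $t_1,\dots,t_{2g+1}$ be the twists along a maximal chain $v_1,\dots,v_{2g+1}$. The word
$$\iota_g=t_1\cdots t_{2g}t_{2g+1}^2t_{2g}\cdots t_1$$
represents the hyperelliptic involution, and $\iota_g^2$ is a good relator. In a hyperelliptic relator each nonseparating letter contributes $-(g+1)/(2g+1)$ to the signature. In genus two each separating letter contributes $-1/5$ [E].

The product of $\iota_2$ is central. A cyclic permutation and Hurwitz moves therefore turn $\iota_2$ into a word with the same product that begins with $t_1^2t_5^2$. The complement of $v_1\cup v_5$ is a four-holed sphere. The lantern relation replaces $t_1^2t_5^2$ by three twists, exactly one of them separating. Call the resulting nine-letter word $\iota_2'$.

| block | $W_-$ | $W_+$ | $(e,\sigma)$ | $(\chi_h,c_1^2)$ | $\delta$ |
|---|---|---|---|---|---|
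| $E(2)$ | $(t_at_b)^6$ | $(t_at_b)^6$ | $(24,-16)$ | $(2,0)$ | 18 |
| $E(3)$ | $(t_at_b)^6$ | $(t_at_b)^{12}$ | $(36,-24)$ | $(3,0)$ | 27 |
| $P$ | $\iota_2'\iota_2$ | $\iota_2^2$ | $(35,-23)$ | $(3,1)$ | 26 |
| $H$ | $(t_1t_2t_3t_4)^{10}$ | $(t_1t_2t_3t_4)^{10}$ | $(76,-48)$ | $(7,8)$ | 55 |

The last two blocks have genus two. By Rokhlin's theorem, $E(3)$ and $P$ are non-spin.

The blocks $E(2)$ and $H$ are spin blocks, with $\beta=a$ and $\beta=v_3$ respectively. In each case the curves of the relator form a basis of $H_1(F)$, so they are all admissible for a unique $q$. The relators have signatures $-8$ and $-24$, so they have type 1 by Rokhlin's theorem.

## 4. Assembling blocks

**Proposition 4.1.** *Let $Z_1,\dots,Z_r$ be blocks. Suppose that either all are spin blocks, or at least one is a non-spin manifold. Then there is a simply connected 4-manifold $X$ with*
$$\chi_h(X)=2+\sum\chi_h(Z_i),\qquad c_1^2(X)=\sum c_1^2(Z_i),$$
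*which is spin in the first case and non-spin in the second. Its homeomorphism type contains infinitely many perfect irreducible symplectic manifolds, and infinitely many perfect irreducible non-symplectic ones.*

*Proof.* **Construction.** In the block $E(2)$, consider the torus $T=b\times S^1$. It meets the sphere $S_a$ once. As in Lemma 3.2, we can make $T$ symplectic, together with nearby parallel copies $T_1,\dots,T_r\subset F\times S^1$. Let $X$ be obtained by summing each $Z_i$ to $E(2)$ along $T_{Z_i}=T_i$.

After scaling the forms, these are symplectic sums [G]. The manifold $X$ is minimal because all the summands are [U]. The invariants $e$ and $\sigma$ add under torus sums. The spin assertions follow from Section 3, since $b$ is admissible.

Each $Z_i\setminus T_{Z_i}$ is simply connected, so the meridians of the $T_i$ are trivial in $X\setminus T$. The punctured sphere $S_a$ then kills the meridian of $T$. By van Kampen's theorem, $X\setminus T$ and $X$ are simply connected. Also $b^+(X)=2\chi_h(X)-1\ge3$.

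The two factors of $T$ bound a thimble and a half section, on opposite sides of $F\times S^1$. Both discs have relative square $-1$, so $T$ lies in a cusp neighborhood. By [FS], for any knot $K$ the manifold $X_K$ is homeomorphic to $X$, is symplectic if $K$ is fibered, and satisfies
$$SW_{X_K}=SW_X\cdot\Delta_K(\exp(2[T])).\tag{1}$$

**Perfectness.** Let $K$ be a two-bridge knot, and perform the surgery with $m=b$. By Lemmas 3.2(1) and 2.2, $E(2)_K$ has a splitting whose hypersurface contains $T_1,\dots,T_r$. Applying Lemma 2.1 once for each $Z_i$ shows that $X_K$ is perfect.

**Irreducibility.** We follow the argument of Kotschick [K]. Let $\kappa_0$ be the canonical class of $(X,\omega)$. By Taubes [T], $SW_X(\kappa_0)=\pm1$, and $\kappa_0$ is the unique basic class with maximal pairing with $\omega$. Moreover, for each basic class $\kappa$, the class $(\kappa_0-\kappa)/2$ is represented by a pseudoholomorphic curve whose only components of negative square are exceptional spheres. Since $X$ is minimal, $(\kappa_0-\kappa)^2\ge0$. The adjunction inequality gives $\kappa\cdot T=0$.

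Let $k$ be the top degree of the symmetrized polynomial $\Delta_K$, and let $\lambda$ be its leading coefficient. By (1), $\kappa_K=\kappa_0+2k[T]$ is a basic class of $X_K$ with invariant $\pm\lambda$. Every basic class of $X_K$ has the form $\kappa'=\kappa+2j[T]$, and therefore
$$(\kappa_K-\kappa')^2=(\kappa_0-\kappa)^2\ge0.\tag{2}$$

Suppose $X_K$ were reducible. Since $SW_{X_K}\neq0$, one summand would be negative definite with $b_2>0$. By Donaldson's theorem and the blow-up formula for negative definite summands, the set of basic classes would be invariant under reflection in a class $\varepsilon$ with $\varepsilon^2=-1$. The number $\kappa_K\cdot\varepsilon$ is odd, so $\kappa_K$ and its reflection differ by a nonzero multiple of $\varepsilon$. This contradicts (2).

**Symplectic examples.** Take the $(2,2k+1)$ torus knots, which are fibered and two-bridge. Restricting (1) to the line $\kappa_0+\mathbb Z[T]$ gives two basic classes that differ by $j[T]$ with $j\ge4k$. So the largest divisibility of a nonzero difference of basic classes tends to infinity with $k$. Hence infinitely many diffeomorphism types occur.

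**Non-symplectic examples.** Take twist knots with $\Delta_K=\lambda t-(2\lambda-1)+\lambda t^{-1}$, where $\lambda\ge2$. These are two-bridge. The values $SW(\kappa_K)=\pm\lambda$ are unbounded, so infinitely many diffeomorphism types occur.

By [T], a symplectic canonical class of $X_K$ would have invariant $\pm1$. It would also be extremal among the basic classes on its line in the direction $[T]$. By (1) its invariant would then be divisible by $\lambda$, a contradiction.

Finally, $X_K$ contains a copy of the $(-2)$-sphere $S_b$, and $b^-(X_K)>1$. With the reversed orientation its Seiberg–Witten invariants therefore vanish, so that orientation is not symplectic either. ∎

## 5. Relators from cyclic covers

Let $p\in\{2,3\}$. Let $C$ be a complex curve of genus $h$, and let $u:C\to\mathbb{CP}^1$ be a map of degree $m$ divisible by $p$, unramified over $0$ and $\infty$. Write $u=f_0/f_1$, where $f_0,f_1$ are sections of $\mathcal L^p$ and $\deg\mathcal L=m/p$. The equation
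$$w^p=s^pf_0+t^pf_1$$
defines a smooth cyclic branched cover $S\to C\times\mathbb{CP}^1$. Its canonical bundle is the pullback of
$$(K_C\otimes\mathcal L^{p-1})\boxtimes\mathcal O(p-3).\tag{3}$$

The regular fiber $F$ of $S\to\mathbb{CP}^1$ has genus $g$, where $2g-2=p(2h-2)+(p-1)m$. Away from the fiber over $\infty$, the surface $S$ is the pullback under $z=s^p$ of the family
$$w^p=zf_0+f_1.\tag{4}$$

A ramification point of $u$ of index $r$ gives an isolated critical point of (4). It has type $w^p-x^r$ and Milnor number $(p-1)(r-1)$. There are no other critical points. A small local perturbation makes (4), over a large disc, into a Lefschetz fibration $L(\theta)$. By Riemann–Hurwitz,
$$|\theta|=(p-1)(2h-2+2m),\qquad\text{and}\qquad S=X_{\theta^p}.$$
Substituting $w=z^{1/p}w'$ for large $|z|$ shows that the product of $\theta$ generates the deck group of $F\to C$.

For $p=2$, the map $S\to C$ is a conic bundle with $2m$ singular fibers, each a pair of $(-1)$-curves. So $S$ is non-spin and $\sigma(\theta^2)=-2m$. These are fibrations of the kind studied by Matsumoto, Cadavid, Korkmaz and Gurtas.

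**Lemma 5.1.** *If $g\ge3$ is odd, then every quadratic form $q$ on $F$ has a nonempty admissible relator of type 1.*

*Proof.* Take $p=2$, $m=4k$ and $h=(g+1-2k)/2$, where $k\in\{1,2\}$. A suitable $u$ is obtained by composing a double cover of $\mathbb{CP}^1$ with a rational function of degree $2k$.

Choose a line bundle $\mathcal N$ with $\mathcal N^2=K_C\otimes\mathcal L$. By (3), its pullback is a square root of $K_S$ on the complement of a regular fiber. So $\theta^2$ is admissible for the corresponding form on $F$. It has type 1 because $S$ is non-spin.

The Arf invariant of this form is the parity of the dimension of the space of sections of the pulled-back bundle on $F$ [At, J]. That dimension is
$$h^0(\mathcal N)+h^0(\mathcal N\otimes\mathcal L^{-1})=h^0(\mathcal N)+h^1(\mathcal N)\equiv\deg\mathcal N+1-h=k\pmod2 .$$
So both Arf invariants occur. Forms with the same Arf invariant are equivalent under $\mathrm{Mod}(F)$, which proves the lemma. ∎

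Let $\mathrm{Mod}(F,q)$ be the stabilizer of $q$. For $g\ge5$ it is generated by the Dehn twists along admissible curves [H, CS].

**Lemma 5.2.** *Let $g\ge5$ be odd, and let $q$ be a quadratic form on $F$.*

1. *Every element of $\mathrm{Mod}(F,q)$ is the product of an admissible word.*
2. *There is a good admissible relator whose last curve crosses some admissible curve once.*

*Proof.* Let $a_1$ be admissible, and choose a curve $b_1$ crossing it once. If $q(b_1)=0$, replace $b_1$ by its band sum with an admissible curve disjoint from $a_1\cup b_1$. Now apply Arf's classification in the complement of $a_1\cup b_1$. We obtain a geometric symplectic basis with
$$q(a_1)=q(b_1)=1,\qquad q(a_2)=q(b_2)=\mathrm{Arf}(q)+1,$$
and with $q=0$ on the other basis curves. Any two such bases differ by an element of $\mathrm{Mod}(F,q)$. So this group is transitive on admissible curves.

Conjugate and cyclically permute the relator of Lemma 5.1. For each admissible $v$ this gives an admissible relator $W_v$ ending in $t_v$. Thus $t_v^{-1}$ is the product of an admissible word, and (1) follows from the generation theorem.

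For (2), take the basis above with its dual arcs. Replace each non-admissible basis curve by its band sum with $a_1$, using a band that misses the arcs. With $a_1$ listed first, the result is a cancelling system $v_1,\dots,v_{2g}$ of admissible curves. The relator $W_{v_1}\cdots W_{v_{2g}}W_{a_1}$ is good, and its last curve crosses $b_1$ once. ∎

## 6. Spin blocks of bounded defect

**Lemma 6.1.** *Let $X\to T^2$ be a relatively minimal Lefschetz fibration with $\ell$ critical points and fiber $F$ of genus at least 2. Let $\phi$ be its monodromy along a nonseparating circle of regular values. Let $Q_\pm$ be words with products $\phi^{\pm1}$. Then for each $n\ge0$ there is a relator $U_n$ with*
$$|U_n|=n\ell+|Q_+Q_-|,\qquad\sigma(U_n)=n\,\sigma(X)+\sigma(Q_+Q_-).$$
*It contains a conjugate of each of $Q_\pm$ as a subword of consecutive letters. If $X$ is spin and $Q_\pm$ are admissible for the induced form on $F$, then $U_n$ is admissible.*

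*Proof.* Cut $X$ along the preimage of the circle. This gives a Lefschetz fibration $V$ over an annulus, with $\sigma(V)=\sigma(X)$ by Novikov additivity. Its two boundary components are oppositely oriented copies of the mapping torus of $\phi$.

Stack $n$ copies of $V$, and cap the two ends with $L(Q_+)$ and $L(Q_-)$. The result is a Lefschetz fibration over $S^2$. Let $U_n$ be a monodromy word for it, read from a system of paths extending those of the two caps. The formulas follow by counting critical points and by Novikov additivity.

In the spin case every piece is spin, and adjacent pieces induce the same spin structure on their common fibers. So the regular fibers carry a locally constant family of quadratic forms, for which every vanishing cycle is admissible. ∎

**Lemma 6.2.** *There is a spin Lefschetz fibration over $T^2$, with connected fibers of odd genus $g\ge19$, that has $3d$ critical points and signature $d$ for some $d>0$.*

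*Proof.* The Cartwright–Steger surface is a ball quotient $\Gamma\backslash\mathbb B^2$ with $e=3$ and $\sigma=1$. Here $\Gamma<G=\mathrm{PU}(2,1)$ is a torsion-free cocompact arithmetic lattice of simple type. Its Albanese map is a fibration over an elliptic curve $E$ with connected fibers of genus 19 [CKY]. The singular fibers are reduced and have only nodes [KY].

Let $G_2\to G$ be the connected double cover. By Stover–Toledo [ST, Theorem 1.1], the preimage of a cocompact arithmetic lattice of simple type in any connected cover of $G$ is residually finite. So the preimage of $\Gamma$ in $G_2$ has a finite-index subgroup $\Gamma'$ that misses the nontrivial element of $\ker(G_2\to G)$. It maps isomorphically onto a subgroup of $\Gamma$, of index $d$ say.

The unitary frame bundle of $X'=\Gamma'\backslash\mathbb B^2$ is $\Gamma'\backslash G$. Its double cover $\Gamma'\backslash G_2$ is nontrivial on each fiber $\mathrm U(2)$. Hence $X'$ is spin.

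Let $E'\to E$ be the finite cover corresponding to the image of $\pi_1(X')$. The lift $X'\to E'$ has only Lefschetz critical points and is surjective on $\pi_1$. The finite map in its Stein factorization is unramified, because the critical points are isolated. It is therefore an isomorphism, and the fibers are connected.

A general fiber is an unramified cover of a genus-19 curve, so $g-1$ is a positive multiple of 18. Finally, $\sigma(X')=d$, and the number of critical points is $e(X')=3d$. ∎

**Proposition 6.3.** *There are spin blocks $\Omega_n$, for $n\ge0$, with $c_1^2(\Omega_n)=18dn+O(1)$ and $\delta(\Omega_n)=O(1)$.*

*Proof.* Take the fibration of Lemma 6.2, with induced form $q$ on its fiber. Its vanishing cycles are admissible, and its monodromy lies in $\mathrm{Mod}(F,q)$. By Lemma 5.2(1) we can choose admissible words $Q_\pm$ in Lemma 6.1. This gives admissible relators $U_n$ of length $3dn+O(1)$ and signature $dn+O(1)$.

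Let $W_*$ be the relator of Lemma 5.1, and let $W_0$ be that of Lemma 5.2(2). Choose $\epsilon_n\in\{0,1\}$ so that the good admissible relator $\widehat U_n=W_*^{\epsilon_n}U_nW_0$ has type 1. Then $\Omega_n=Z(\widehat U_n,\widehat U_n)$ is a spin block with $e=6dn+O(1)$ and $\sigma=2dn+O(1)$. Both estimates follow. ∎

### Proof of Theorem A

By Proposition 6.3 there is a constant $M$ with the following property. Every integer $c\ge0$ can be written as
$$c=c_1^2(\Omega)+r,\qquad 0\le r\le M,\qquad \delta(\Omega)\le M,$$
where $\Omega$ is one of the $\Omega_n$ or is omitted. Put $C_0=27M+63$, and let $0\le c\le9\chi-C_0$.

In case (1), start with the list of blocks consisting of $\Omega$ and $r$ copies of $P$. In case (2), both $c$ and $c_1^2(\Omega)$ are divisible by 8, and we start with $\Omega$ and $r/8$ copies of $H$.

Let $\chi_0$ be 2 plus the sum of $\chi_h$ over the list. In both cases the values of $c_1^2$ add up to $c$, and $9\chi_0-c\le18+27M$. Hence $\chi-\chi_0\ge5$.

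In case (1), write $\chi-\chi_0=2i+3j$ with $i\ge0$ and $j\ge1$. Add $i$ copies of $E(2)$ and $j$ copies of the non-spin block $E(3)$ to the list.

In case (2), Rokhlin's theorem for the spin blocks gives $c\equiv8\chi_0\pmod{16}$, so $\chi-\chi_0$ is even. Add $(\chi-\chi_0)/2$ copies of $E(2)$.

Proposition 4.1 now gives the required manifolds. The value 946 is obtained in the next section. ∎

## 7. Explicit results in the non-spin case

We use the following result of Baykur–Stipsicz–Szabó [BSS, Theorem A and §2.1], which is modeled on the Cartwright–Steger surface.

> There is a genus-19 Lefschetz fibration over $T^2$ with signature 1 and three critical points, all with nonseparating vanishing cycles. Its monodromy along a standard generator of the base is a product $\rho_1\rho_2$ of two maps of order 3, each with exactly three fixed points.

In the notation of [BSS], $\rho_1=Q$ and $\rho_2=R^{-1}$.

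An order-3 map of the genus-19 surface $F$ with three fixed points has a quotient $C$ of genus 6. The covering is given by a character with values in $\mathbb Z/3$. Its values around the three branch points are nonzero and sum to zero, so they are equal. By pushing one branch point around loops, we can make the character vanish on the handles of $C$. Thus the cover is trivial over $C^\circ=C\setminus\operatorname{int}\Delta$, for a suitable disc $\Delta$ containing the branch points. In particular, all such maps are conjugate up to inversion. This is a case of Nielsen's classification.

From now on, $\theta$ denotes the word of Section 5 for $(p,h,m)=(3,6,3)$, with $u$ simply ramified. It has genus 19 and 32 letters. Its curves come in pairs crossing once, so they are nonseparating. Its product $\rho$ has order 3 and three fixed points. The surface $X_{\theta^3}$ has $e=24$, and $c_1^2=0$ by (3). Hence $\sigma(\theta^3)=-16$.

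Each $\rho_i$ is conjugate to $\rho^{\pm1}$. So $\rho_i$ and $\rho_i^{-1}$ are the products of words $x_i$ and $x_i'$ which are, in some order, simultaneous conjugates of $\theta$ and $\theta^2$. Apply Lemma 6.1 with $Q_+=x_1x_2$ and $Q_-=x_2'x_1'$. Up to cyclic permutation, $Q_+Q_-$ is a product of two conjugates of $\theta^3$. We obtain relators $U_n$, each containing a conjugate of $\theta\theta$, with
$$|U_n|=3n+192,\qquad \sigma(U_n)=n-32\qquad(n\ge0).\tag{5}$$

### The constant 946

The relator $\iota_g^2$ has length $8g+4$ and signature $-4g-4$. Together with (5), this gives two families of blocks, for $n,j\ge0$.

| block | $(\chi_h,c_1^2)$ | $\delta$ |
|---|---|---|
| $Z(U_n\iota_{19}^2,\ \iota_{19}^2)$ | $(n+60,\ 9n+288)$ | $252$ |
| $Z(\iota_3^{2j+2},\ \iota_3^2)$ | $(3j+4,\ 8j)$ | $19j+36$ |

If $c\ge288$, realize $c$ by one block of the first family and at most eight copies of $P$. If $0\le c<288$, use one block of the second family with $j\le35$, and at most seven copies of $P$. With $\chi_0$ defined as before,
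$$9\chi_0-c\le 18+\max(252+8\cdot26,\ 701+7\cdot26)=901 .$$
So $c\le9\chi-946$ implies $\chi-\chi_0\ge5$, and the proof of Theorem A(1) concludes as before. ∎

### Proof of Theorem B

**Step 1: the handles of $L(\theta)$.** After rescaling (4),
$$L(\theta)=\{w^3=zf_0+\epsilon f_1,\ |z|\le1\}$$
for small $\epsilon\ne0$. At $\epsilon=0$ this space has three singular points $w^3=zx$, of type $A_2$. The Milnor fiber of such a point is diffeomorphic, relative to its boundary, to the minimal resolution. So $L(\theta)$ is diffeomorphic to the minimal resolution of $\{w^3=zf_0,\ |z|\le 1\}$, compatibly with the boundary fibrations.

This resolution is a plumbing of a disc bundle over $C$ with three chains of two spheres, one chain at each zero of $f_0$. Choose $\Delta$ as above, so that $f_0$ has a cube root over $C^\circ$. The part over $C^\circ$ is then $C^\circ\times D^2$, with $z=w^3$. The rest of the plumbing consists of seven 2-handles, attached away from $C^\circ\times\partial D^2$.

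Each boundary fiber meets $C^\circ\times\partial D^2$ in three sheets $C^\circ\times\{pt\}$, which $\rho$ permutes cyclically. Let $\Sigma\subset F$ be one sheet of the reference fiber. Lemma 3.1, applied to $C^\circ\times D^2$, gives:

$(**)$ If the curves of a word $\eta$ include a chain of 12 curves in $\Sigma$, then $L(\theta\eta)$ and $L(\eta\theta)$ are simple.

**Step 2: the word $\eta$.** Apply Section 5 with $(p,h,m)=(2,6,16)$, which again gives genus 19. Choose $u$ with a totally ramified point. For example, compose a hyperelliptic map branched over 0 with $z\mapsto z^8$, and then with a general Möbius map. Call the resulting word $\eta$.

The relator $\eta^2$ has length 84 and signature $-32$. Its curves are nonseparating, since they are admissible for some form by the argument of Lemma 5.1. The critical point $w^2-x^{16}$ contributes a chain $v_1,\dots,v_{15}$ to $\eta$.

Conjugate $\eta$ so that $\Sigma$ is a regular neighborhood of $v_1\cup\dots\cup v_{12}$. The curve $v_{14}$ lies in $F\setminus\Sigma$ and is nonseparating there. After a further conjugation supported in $F\setminus\Sigma$, we may assume that $v_{14}=\rho(v)$, where $v\subset\Sigma$ is a band sum of $v_1$ and $v_3$.

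**Step 3: the manifolds.** After a cyclic permutation and a conjugation, write $U_n=\theta\theta U'$. Let $X_n$ be the Lefschetz fibration with relator
$$\theta\eta\cdot\eta\theta U'.$$
By $(**)$, $X_n=L(\theta\eta)\cup L(\eta\theta U')$ is a splitting, so $X_n$ is perfect. It is a fiber sum of $X_{U_n}$ and $X_{\eta^2}$, so it is symplectic and minimal [U]. A simply connected minimal symplectic 4-manifold with $b^+>1$ is irreducible [K].

Suppose $X_n$ were spin. Then all its vanishing cycles would be admissible for some $q$, and $\rho$ would preserve $q$. This gives
$$q(v_{14})=q(v)=q(v_1)+q(v_3)=0,$$
a contradiction.

Finally, (5) gives $e(X_n)=3n+204$ and $\sigma(X_n)=n-64$. Thus $\chi_h=n+35$ and $\delta=99$. For $n=64$ we have $\sigma=0$ and $b_2=394$. By Freedman's theorem $X_{64}$ is homeomorphic to $\#_{197}(\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2)$. Being irreducible, it is not diffeomorphic to it. ∎
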